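\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\cF}{\mathcal F^{uu}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}

\title{Transverse measures of typical strong-unstable foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

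\begin{document}

\begin{abstract}
For almost every $C^\infty$ partially hyperbolic diffeomorphism, the strong-unstable foliation has finitely many ergodic invariant transverse measures, and there are finitely many ergodic measures of maximal $u$-entropy. Each minimal set of the foliation carries a single transverse measure, to which the hitting measures of its leaves converge exponentially fast. If volume is preserved, the whole foliation is minimal and uniquely ergodic. Nothing is assumed about the dimension, the integrability or the Lyapunov exponents of the center. The results come from a resonance expansion, with square-root error term, for the action on differential forms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An invariant transverse measure of a foliation assigns masses to cross-sections in a way that is preserved by holonomy. Such measures are to foliations what invariant probabilities are to flows, and they exist whenever some leaf has subexponential growth (Plante~\cite{Pla}). The unstable foliation of a mixing hyperbolic system has only one, up to scaling (Furstenberg~\cite{Fur}, Bowen, Marcus~\cite{BM}). Its product with suitable measures on the leaves is the measure of maximal entropy (Margulis~\cite{Mar}, Ruelle, Sullivan~\cite{RS}).

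Much less is known about the strong-unstable foliation $\cF$ of a partially hyperbolic diffeomorphism, because the center direction may pull nearby leaves apart. Ures, Viana, Yang, Yang~\cite{UVYY1,UVYY2} treated maps that factor over a linear Anosov map and whose center is mostly contracting. They showed that measures of maximal $u$-entropy give rise to transverse measures, and that these attract the hitting measures of iterated leaves exponentially fast. They suggested that such behavior may be typical among partially hyperbolic systems in general, and conjectured it for perturbations of time-one maps of transitive Anosov flows.

Other progress has also needed special structure. Margulis measures were constructed near time-one maps by Buzzi, Fisher, Tahzibi~\cite{BFT}, and for Anosov maps of tori by Humbert~\cite{Hum}. Buzzi, Shi, Yang, Yang~\cite{BSYY} obtained a weak version for one-dimensional foliations with homogeneous growth, as a first step towards unique ergodicity and effective equidistribution. When the center is one-dimensional, there are finiteness and minimality theorems for strong-unstable laminations, by Crovisier, Potrie, Sambarino~\cite{CPS}, Avila, Crovisier, Wilkinson~\cite{ACW} and Crovisier, Potrie~\cite{CP}. Those of \cite{CPS,CP} hold on $C^1$-open and dense sets, and \cite{CP} asks about the $C^r$ topology. Tsujii, Zhang~\cite{TZ} proved exponential convergence of smooth measures near time-one maps of generic conservative Anosov flows in dimension three.

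Here we confirm the expectation of \cite{UVYY2} for typical smooth maps, with no structural hypothesis. For almost every partially hyperbolic diffeomorphism we obtain:
\begin{itemize}
\item finiteness of the ergodic transverse measures of $\cF$, and of the ergodic measures of maximal $u$-entropy;
\item unique ergodicity and exponential equidistribution on every minimal set;
\item unique ergodicity of the whole foliation, in the conservative case.
\end{itemize}

A simple example shows what this means. Let $f_0=A\times\mathrm{id}$ on $\mathbb T^2\times X$, where $A$ is a hyperbolic automorphism and $X$ is a closed connected manifold. Every torus $\mathbb T^2\times\{x\}$ carries its own transverse measure, so there is a continuum of ergodic ones. After a conservative perturbation the center exponents may be zero or have both signs, and the coupling argument of \cite{UVYY2} does not apply. Nevertheless, for almost every small conservative perturbation only one transverse measure is left, and the iterates of every unstable segment hit every cross-section according to it, up to an exponentially small error.

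The mechanism is as follows. We perturb the map at a sequence of small scales, using independent random parameters. We expand the $n$th power of its action on forms by averaging over the parameters of the $j$th scale at a single time, of order $j^2$. Terms that contain an average are smoothing. In the moments of the remaining term, all orbits cancel exactly, except those that come very close to one another or to themselves at all these times. Such orbits have lost half of their entropy. A renewal equation turns this gain into a spectral statement about the perturbed map itself.

Random local perturbations have been used to obtain typical properties by Tsujii~\cite{Tsu} and, in the $C^1$ topology, in \cite{Gen}. Gossart~\cite{Gos} studied traces of transfer operators for random roof functions. The telescoping expansion and the use of high moments are modeled on the spectral theory of random graphs, especially Bordenave~\cite{Bor}. Operator renewal equations are due to Sarig~\cite{Sar}. Testing along disks in a cone follows Dolgopyat~\cite{Dol} and Gou\"ezel, Liverani~\cite{GL}.

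\section{Statement of main results}

Let $M$ be a closed connected smooth manifold of dimension $d\ge2$, with a volume form. A diffeomorphism $f$ is \emph{partially hyperbolic} if there is an invariant splitting $TM=E^{cs}\oplus E^{uu}$ into non-trivial bundles such that $E^{uu}$ is uniformly expanded and dominates $E^{cs}$. Put $u=\dim E^{uu}$. We write $W(x)$ for the leaf of $\cF$ through $x$, $W_R(x)$ for the ball of radius $R$ in it, and $\vol$ for the volume along leaves. A set is \emph{saturated} if it is a union of leaves. A \emph{minimal set} is a minimal non-empty compact saturated set. For $\Lambda$ compact, invariant and saturated, let
\begin{equation}\label{e.h}
h(\Lambda)=\limsup_n\frac1n\log\sup_{x\in\Lambda}\vol f^n(W_1(x)).
\end{equation}

In Section~\ref{s.random} we construct an explicit random volume-preserving $C^\infty$ diffeomorphism $H_\omega$, whose law has the identity in its support. We say that a property holds for \emph{almost every} partially hyperbolic diffeomorphism if, for every $C^\infty$ diffeomorphism $f_0$ and almost every $\omega$, the map $f_\omega=f_0\circ H_\omega$ has the property whenever it is partially hyperbolic. This is a form of prevalence~\cite{HSY}. It implies that the property is $C^\infty$-dense among partially hyperbolic diffeomorphisms, and also among the conservative ones.

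\begin{main}[Finiteness]\label{A}
For almost every partially hyperbolic diffeomorphism:
\begin{enumerate}
\item $\cF$ has finitely many ergodic invariant transverse measures, up to scaling, and every invariant transverse measure is a combination of them;
\item there are finitely many ergodic measures of maximal $u$-entropy.
\end{enumerate}
\end{main}

Every minimal set carries a transverse measure. So there are finitely many minimal sets, and $f$ permutes them.

\begin{main}[Exponential convergence]\label{B}
For almost every partially hyperbolic diffeomorphism $f$ the following holds. Let $\Lambda$ be a minimal set, $q$ its period, $F=f^q$, and $h$ the growth rate \eqref{e.h} of $F$ on $\Lambda$. The leaves of $\Lambda$ carry a continuous family $m$ of fully supported Radon measures with $m(F(A))=e^hm(A)$. Moreover:
\begin{enumerate}
\item $\Lambda$ carries a unique invariant transverse measure $\tau=\{\tau_S\}$ such that the local product $\mu_\Lambda=m\times\tau$ is a probability;
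\item if $x\in\Lambda$, $S$ is a cross-section, and $g$ and $\hat\psi$ are compactly supported $\alpha$-H\"older functions on $W(x)$ and $S$, then
$$
e^{-nh}\sum_{y\in S\cap W(F^n(x))}g(F^{-n}(y))\,\hat\psi(y)=m(g)\int\hat\psi\,d\tau_S+O(\theta^n),
$$
where $\theta<1$ depends only on $f$ and $\alpha$;
\item $\mu_\Lambda$ is the only $F$-invariant probability on $\Lambda$ with $u$-entropy $h$, no other has larger $u$-entropy, and $(F,\mu_\Lambda)$ has exponential decay of correlations for H\"older observables.
\end{enumerate}
In (2) one may also take for $g$ the indicator of $W_R(x)$, for almost every $R>0$.
\end{main}

\begin{main}[Unique ergodicity]\label{C}
For almost every conservative partially hyperbolic diffeomorphism, $\cF$ is minimal. Hence it is uniquely ergodic, and Theorem~\ref{B} holds with $\Lambda=M$ and $q=1$. Unique ergodicity of $\cF$ is also generic among conservative partially hyperbolic diffeomorphisms of class $C^\infty$, and among those of class $C^1$.
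\end{main}

In the dissipative case a measure of maximal $u$-entropy need not live on minimal sets. It does if $f$ has \emph{homogeneous growth}, by which we mean that for some $C$ and $R$
\begin{equation}\label{e.hg}
\vol f^n(W_1(x))\le C\vol f^n(W_R(y))\quad\text{for all }x,y\in M\text{ and }n\ge0 .
\end{equation}

\begin{main}\label{D}
For almost every partially hyperbolic diffeomorphism $f$, if \eqref{e.hg} holds then the ergodic measures of maximal $u$-entropy are exactly the measures $\frac1q\sum_{i<q}f^i_*\mu_\Lambda$, where $\Lambda$ is a minimal set and $q$ is its period.
\end{main}

\begin{example}\label{ex}
Every diffeomorphism $C^1$-close to the time-one map of a transitive Anosov flow satisfies \eqref{e.hg}; see Section~\ref{s.CD}. So Theorems~\ref{B} and~\ref{D} prove Conjecture~2.3 of \cite{UVYY2} for almost every smooth perturbation, conservative or not, in every dimension.
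\end{example}

All of this is deduced from the next result. Forms are twisted by the orientation of $E^{uu}$, so that they can be integrated along leaves.

\begin{main}[Resonance expansion]\label{E}
For almost every partially hyperbolic diffeomorphism $f$ and every $\eps>0$, there are finitely many numbers $\zeta_i\in\mathbb C$, integers $k_i\ge0$ and linear functionals $T_i$, $\Phi_i$ such that
$$
\int g\,f^{n*}\varphi=\sum_i n^{k_i}\zeta_i^n\,T_i(\varphi)\,\Phi_i(g)+O\big(e^{(h(M)/2+\eps)n}\big)
$$
for every smooth $u$-form $\varphi$ and every smooth compactly supported function $g$ on any leaf.
\end{main}

\begin{remark}
Some maps must be excluded, as the product $A\times\mathrm{id}$ shows. This is so even in Example~\ref{ex}: the time-one map of a suspension with constant irrational roof has a measure of maximal $u$-entropy with connected support that is not mixing. Our method gives no criterion for a given map to be typical, and no open set of typical maps.
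\end{remark}

\begin{conjecture}
Theorems~\ref{A} to~\ref{D} hold on a $C^\infty$-open and dense set.
\end{conjecture}

Section~\ref{s.prelim} sets up the tools and states a local version of Theorem~\ref{E}. Sections~\ref{s.A} to~\ref{s.CD} deduce Theorems~\ref{A} to~\ref{D} from it. Section~\ref{s.count} contains a deterministic estimate on orbits with many close returns, and Section~\ref{s.E} uses it to prove the expansion.

\section{Preliminaries}\label{s.prelim}

The letters $C$, $c$ and $\theta<1$ denote positive constants that may change from line to line. For $A\subset M$ we put $A^{+R}=\bigcup_{x\in A}W_R(x)$.

\subsection{Cones and volume growth}\label{s.cones}

Choose an adapted metric and a narrow cone field $\cC$ around $E^{uu}$. All maps in some $C^1$-neighborhood of $f$ send $\cC$ into itself, expand its vectors by at least $\lambda>1$, and have Lipschitz constant at most $L\ge2$. A \emph{$u$-disk} is an immersed $u$-dimensional disk tangent to $\cC$.

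Since the cone is narrow, there is $\delta_0\in(0,1)$ with the following property, at all points of a $u$-disk at distance at least $\delta_0$ from its boundary. Intrinsic balls of radius $t\le\delta_0/2$ have volume comparable to $t^u$, and intrinsic distances below $\delta_0/2$ are at most twice the distances in $M$. Fix $\delta=\delta_0/(100L)$.

\begin{lemma}\label{l.growth}
Let $\Lambda$ be compact, invariant and saturated, and let $p>h(\Lambda)$. There are $C$, a compact neighborhood $K$ of $\Lambda$ and a $C^1$-neighborhood $\mathcal U$ of $f$ such that the following holds. Let $F^n=F_n\circ\dots\circ F_1$ with $F_i\in\mathcal U$. Let $A$ be a subset of a $u$-disk, of intrinsic diameter at most $\delta$ and at distance at least $\delta_0$ from the boundary. If $F^i(A)\subset K$ for $0\le i<n$, then $F^n(A)$ is a union of at most $Ce^{pn}$ sets of intrinsic diameter at most $\delta$.
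\end{lemma}

\begin{proof}
Choose $n_0$ such that each $f^{n_0}(W_{2\delta}(x))$, $x\in\Lambda$, is covered by at most $e^{pn_0}$ intrinsic balls of radius $\delta/8$. A $u$-disk that passes near $\Lambda$, and whose tangent spaces are close enough to $E^{uu}$, is locally $C^1$-close to a leaf of $\Lambda$, by compactness and unique integrability. For such disks, and for $K$ and $\mathcal U$ small, the conclusion therefore holds with $n=n_0$ and $C=1$. By domination, the tangent spaces of every $u$-disk become and remain that close after a bounded number of steps, if $\mathcal U$ is small. Now iterate.
\end{proof}

\subsection{Forms and transverse measures}

A \emph{form} is a $u$-form with coefficients in the orientation bundle of $E^{uu}$. It restricts to a signed density on each $u$-disk, and it can be pulled back by any map that preserves $\cC$. Fix a smooth form $\varphi_0$ that is positive on all $u$-planes in $\cC$. From now on $\vol$ is the restriction of $\varphi_0$ to the leaves, which changes volumes by bounded factors only.

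Fix a large integer $s$. A \emph{test function} is a compactly supported $C^s$ function $g$ on a leaf, and we write $\varphi(g)=\int g\varphi$. For $\Lambda$ compact, invariant and saturated, let $\cB(\Lambda)$ be the completion of the smooth complex forms for the seminorm
$$
\|\varphi\|_\Lambda=\sup\{|\varphi(g)|:\ \supp g\subset W_1(x),\ x\in\Lambda,\ \|g\|_{C^s}\le1\}.
$$
An element $\Phi\in\cB(\Lambda)$ is a family of distributions on the leaves of $\Lambda$. If it is non-negative, it is a family of Radon measures.

Leaves are simply connected and vary continuously, so a test function on $W(x)$ extends to a continuous family of test functions $g_y$ on the leaves $W(y)$, for $y$ near $x$. Then $\Phi(g_y)$ is continuous in $y$, being a uniform limit of continuous functions. In particular,
\begin{equation}\label{e.closed}
\{x\in\Lambda:\Phi\text{ vanishes on }W(x)\}\quad\text{is compact and saturated.}
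\end{equation}
Pull-back and multiplication by smooth functions act on $\cB(\Lambda)$. Cutting $g\circ f^{-n}$ with a partition of unity gives
\begin{equation}\label{e.chop}
\|f^{n*}\Phi\|_\Lambda\le e^{(h(\Lambda)+o(1))n}\,\|\Phi\|_\Lambda .
\end{equation}

Invariant transverse measures are as in \cite{BM,UVYY2}, and are finite on compact cross-sections. Such a measure $\tau$ defines a finite measure $\bar\tau=\vol\times\tau$ on $M$. It also defines a bounded functional $\langle\tau,\cdot\rangle$ on $\cB(M)$, by integrating first along plaques. We have $\langle f_*\tau,\Phi\rangle=\langle\tau,f^*\Phi\rangle$. Equivalently, $\overline{f^n_*\tau}$ is the image of $\Jac f^n\cdot\bar\tau$ under $f^n$, where the Jacobian is taken along leaves. For any family $m$ of measures on the leaves, Fubini's theorem and holonomy invariance give
\begin{equation}\label{e.mt}
\int m(W_R(x))\,d\bar\tau(x)=\int\vol W_R(y)\,d(m\times\tau)(y).
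\end{equation}

The leaves have polynomial growth, so every non-empty compact saturated set carries an invariant transverse measure~\cite{Pla}. Two ergodic transverse measures are proportional or mutually singular, and a non-ergodic one is a sum of two non-zero mutually singular ones \cite[Section~3.5]{UVYY2}.

\subsection{Entropy along leaves}

Let $\nu$ be an invariant probability. There is a measurable partition $\xi$ into bounded subsets of leaves such that $f^{-1}\xi$ refines $\xi$ and $\xi(x)$ is a neighborhood of $x$ in $W(x)$ for $\nu$-almost every $x$. The \emph{$u$-entropy} of $\nu$ is $H_\nu(f^{-1}\xi\mid\xi)$; see \cite{LS,Yan}.

The $u$-entropy is at most the volume growth rate of $\nu$-typical leaves, and its supremum is the largest growth rate of a leaf~\cite{HHW}. For the maps we consider this supremum is $h(M)$, by Lemma~\ref{l.m} below. The next lemma is Ledrappier's argument~\cite{Led}; see also \cite{BFT}.

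\begin{lemma}\label{l.entropy}
Let $m\in\cB(\Lambda)$ be non-negative, with $f^*m=e^hm$. Let $\nu$ be an invariant probability on $\Lambda$ such that $\nu$-almost every $x$ lies in the support of $m|W(x)$. Then the $u$-entropy of $\nu$ is at most $h$. Equality holds if and only if the conditional measures of $\nu$ on $\xi$ are the normalized restrictions of $m$.
\end{lemma}

\begin{proof}
The function $\beta(x)=\log m(\xi(x))$ is finite almost everywhere, and
$$
0\le-\log\frac{m((f^{-n}\xi)(x))}{m(\xi(x))}=nh+\beta(x)-\beta(f^n(x)).
$$
A coboundary that is bounded below is integrable and has integral zero~\cite{LS}. So Jensen's inequality gives $H_\nu(f^{-n}\xi\mid\xi)\le nh$. Equality holds exactly when the two families of probabilities agree on the atoms of $f^{-n}\xi$. These atoms shrink to points.
\end{proof}

\subsection{The random perturbation}\label{s.random}

Fix a reference metric and a finite atlas of volume-preserving charts. For all $j$ larger than some constant $j_*$, put
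$$
\varrho_j=\exp(-j^{5/4}),\qquad a_j=\exp(-j^{3/2}).
$$
Choose finitely many divergence-free vector fields $Y_{j,i}$ such that:
\begin{itemize}
\item $Y_{j,i}$ is supported in a ball $B(c_{j,i},\varrho_j/2)$, and for each $j$ these balls have overlap bounded by a constant independent of $j$;
\item $\|Y_{j,i}\|_{C^k}\le C_k\varrho_j^{-k}$ for every $k$;
\item on each ball of radius $c\varrho_j$, some $d$ of the fields $Y_{j,i}$ coincide with the coordinate fields of one chart.
\end{itemize}
They are obtained by cutting off constant fields. For instance, $\partial_2(\beta x_2)\partial_1-\partial_1(\beta x_2)\partial_2$ is divergence-free and equals $\partial_1$ where the bump function $\beta$ is identically $1$.

Let the $\omega_{j,i}$ be independent random variables with a common $C^\infty$ density on $\mathbb R$, which is positive exactly on $(-1,1)$. They form a point $\omega$ of a compact product space $\Omega$. We call $\omega_j=(\omega_{j,i})_i$ the $j$th \emph{layer}. Let $H_j$ be the time-one map of $a_j\sum_i\omega_{j,i}Y_{j,i}$, and let
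$$
H_\omega=\lim_{j\to\infty}H_{j_*+1}\circ H_{j_*+2}\circ\dots\circ H_j .
$$
Since $\sum_ja_j\varrho_j^{-k}<\infty$ for every $k$, the limit is a $C^\infty$ diffeomorphism and depends continuously on $\omega$. For large $j$, the layers of index at least $j$ together move points by less than $\varrho_j/4$. Hence, for large $j$:
\begin{itemize}
\item[(L)] the germ of $f_\omega=f_0\circ H_\omega$ at $x$ depends on the layer $\omega_j$ only through the $\omega_{j,i}$ with $d(c_{j,i},x)\le\varrho_j$.
\end{itemize}

\subsection{The local resonance expansion}

Let $\cL$ be a linear map on a space of $C^s$ sections, which is included in $\cB(M)$. We say that $\cL$ \emph{has an expansion with rate $r$} if
\begin{equation}\label{e.exp}
\Big\|\cL^n\varphi-\sum_in^{k_i}\zeta_i^n\,T_i(\varphi)\,\Phi_i\Big\|_M\le Cr^n\|\varphi\|_{C^s}\quad\text{for all }n\ge1 .
\end{equation}
Here the sum is finite, $\zeta_i\in\mathbb C\setminus\{0\}$, $k_i\ge0$, the $T_i$ are bounded functionals on $C^s$, and $\Phi_i\in\cB(M)$. The $\zeta_i$ are the \emph{resonances}. We write $\cE$ for the span of the $\Phi_i$ and $\cE'$ for the span of the $T_i$.

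\begin{theorem}\label{t.local}
For almost every partially hyperbolic diffeomorphism $f$:
\begin{enumerate}
\item For every non-empty compact invariant saturated set $\Lambda$ and every $r>e^{h(\Lambda)/2}$, there is a smooth function $\chi:M\to[0,1]$, equal to $1$ near $\Lambda$, such that $\cL\varphi=\chi f^*\varphi$ has an expansion with rate $r$ on forms, for all large $s$.
\item The operator $\psi\mapsto\psi\circ f$ has an expansion with some rate $r<1$ on functions, for all large $s$. Here $\psi$ is identified with $\psi\varphi_0\in\cB(M)$.
\end{enumerate}
\end{theorem}

Theorem~\ref{E} is the case $\Lambda=M$ of part (1). The proof is postponed to Section~\ref{s.E}. In the next three sections $f$ is any map that satisfies these two conclusions. Observe that on the leaves of $\Lambda$ the operator in (1) is just $f^*$.

\section{Proof of Theorem~\ref{A}}\label{s.A}

\subsection{Finiteness of transverse measures}

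Different leaves may grow at different rates. We first separate them accordingly.

\begin{lemma}\label{l.filter}
Let $\Lambda$ be non-empty, compact, invariant and saturated. Take $r$ with $h(\Lambda)/2<\log r<2h(\Lambda)/3$. There are $b\in(\log r,2h(\Lambda)/3)$ and a compact invariant saturated set $\Lambda'\subset\Lambda$, which is empty or has $h(\Lambda')<b$, with the following property. Each $x\in\Lambda\setminus\Lambda'$ has a neighborhood in $M$ on which, for some $R$ and $c$,
\begin{equation}\label{e.lower}
\vol f^n(W_R(y))\ge ce^{bn}\quad\text{for all }n\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Take $\cL$ from Theorem~\ref{t.local}(1), and choose $b$ so that no resonance has modulus $e^b$. Write the sum in \eqref{e.exp} as $\sum_\zeta\zeta^nP_\zeta(\varphi,n)$, with distinct $\zeta$ and with $P_\zeta$ polynomial in $n$. Let $\Lambda'$ be the set of $x\in\Lambda$ such that all the $P_\zeta(\varphi,\cdot)$ with $|\zeta|>e^b$ vanish on $W(x)$. It is compact and saturated by \eqref{e.closed}. By \eqref{e.exp}, its leaves grow uniformly at a rate less than $b$.

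Let $x\in\Lambda\setminus\Lambda'$. Choose $\varphi$, $|\zeta|>e^b$ and a test function $g$ on $W(x)$ with $P_\zeta(\varphi,\cdot)(g)\neq0$. Let $Q$ be a polynomial with $Q(\zeta)\ne0$ that vanishes to high order at the other resonances. For $y$ near $x$,
$$
(Q(\cL)\cL^n\varphi)(g_y)=\zeta^nP_y(n)+O(r^n),
$$
where $P_y$ is a polynomial of degree at most some $k$, continuous in $y$, and $P_x\ne0$. So $\max_{n\le i\le n+k}|P_y(i)|\ge cn^{-k}$ for $y$ near $x$. The left side above is at most $C\vol f^n(W_R(y))$ in modulus, if $W_R(y)$ contains the support of $g_y$. As $|\zeta|>e^b>r$, this proves \eqref{e.lower}. It also shows that $\Lambda'$ is the union of the leaves of $\Lambda$ in which all balls grow at a rate less than $b$. So $\Lambda'$ is invariant.
\end{proof}

Put $\Lambda_0=M$ and $\Lambda_{i+1}=\Lambda_i'$, with corresponding data $\chi_i$, $r_i$, $b_i$. A non-empty set has $h(\Lambda)\ge u\log\lambda$, so $\Lambda_{i_*}$ is empty for some $i_*$.

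We choose compact neighborhoods $K_i$ of $\Lambda_i$ by descending induction, starting from $K_{i_*}=\emptyset$. Given $K_{i+1}$, cover $\Lambda_i\setminus\operatorname{int}K_{i+1}$ by finitely many open neighborhoods as in Lemma~\ref{l.filter}. Call their union $G_i$, and put $U_i=G_i\cup\operatorname{int}K_{i+1}$. Take $K_i$ so small that:
\begin{itemize}
\item $K_i^{+2}$ is contained in $U_i$ and in the interior of $\{\chi_i=1\}$;
\item if $i\ge1$, Lemma~\ref{l.growth} holds for $K_i$ with some $p<b_{i-1}$.
\end{itemize}
Note that $K_0=M$.

Let $X_i$ be the set of points $x$ for which $i$ is the largest index such that $K_i$ contains the $\alpha$-limit set of $x$. That limit set depends only on the leaf of $x$. So the $X_i$ are invariant saturated Borel sets, and they partition $M$. It suffices to bound, for each $i$, the number of mutually singular non-zero transverse measures carried by $X_i$. Fix $i$, drop it from the notation, and write $K'=K_{i+1}$.

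\begin{lemma}\label{l.w}
Let $w=\prod_{l\ge1}\chi\circ f^{-l}$. If $\tau$ is carried by $X$, then the functional $\varphi\mapsto\langle\tau,w\varphi\rangle$ belongs to $\cE'$.
\end{lemma}

\begin{proof}
Let $\tau_n=f^{-n}_*\tau$. The bound \eqref{e.lower} holds on $G^{+1}$, for some $R$ and $c$. Applying \eqref{e.mt} to the measures $\Jac f^n\cdot\vol$ gives
$$
ce^{bn}\,\bar\tau_n(G^{+1})\le C\int\Jac f^n\,d\bar\tau_n=C\,\bar\tau(M).
$$

Let $Z$ be the set of points whose whole backward orbit lies in $U$. A point of $Z\cap X$ has a first backward iterate outside $K'$, and that iterate lies in $G$. Put $G^{(l)}=\{y\in G:f(y),\dots,f^l(y)\in K'\}$. By \eqref{e.mt} and Lemma~\ref{l.growth},
$$
\bar\tau_n(Z)\le\sum_{l\ge0}\int_{G^{(l)}}\Jac f^l\,d\bar\tau_{n+l}\le C\sum_{l\ge0}e^{pl}\,\bar\tau_{n+l}(G^{+1})\le Ce^{-bn}.
$$

Fix a finite smooth partition of unity subordinate to foliation boxes whose plaques have diameter less than $1$. It writes $\langle\tau_n,\cdot\rangle$ as an integral of test functions on plaques. Let $\sigma_n$ be the part of this integral coming from the plaques contained in $Z$. Its norm on $\cB(M)$ is at most $C\bar\tau_n(Z)$. By \eqref{e.exp}, the functional $\varphi\mapsto\sigma_n(\cL^n\varphi)$ is within $Cr^ne^{-bn}$ of $\cE'$, and this tends to zero.

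On the other hand, $\sigma_n(\cL^n\varphi)=\langle\tau,w_n\varphi\rangle$. Here $w_n(x)$ is $\prod_{l=1}^n\chi(f^{-l}(x))$ multiplied by the density of $\sigma_n$ with respect to $\bar\tau_n$ at $f^{-n}(x)$. If $x\in X$, then $W_1(f^{-l}(x))\subset U$ for all large $l$, and so this density is $1$ for large $n$. Hence $w_n\to w$ boundedly on $X$. Since $\cE'$ is closed, the lemma follows.
\end{proof}

Let $\tau^1,\dots,\tau^k$ be non-zero, mutually singular and carried by $X$. For $x\in X$ we have $w(f^{-n}(x))=1$ for all large $n$. So, after applying $f^{-n}_*$ to all of them, we may assume that each measure $w\bar\tau^a$ is non-zero. These measures are mutually singular, hence linearly independent as functionals on forms. Lemma~\ref{l.w} gives $k\le\dim\cE'$.

Thus the number of mutually singular non-zero transverse measures is bounded. The splitting of a non-ergodic measure must therefore stop after finitely many steps, and there are finitely many ergodic ones up to scaling. This proves part (1).

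\subsection{Margulis measures}

\begin{lemma}\label{l.m}
Let $\Lambda$ be non-empty, compact, invariant and saturated, and put $h=h(\Lambda)$. Suppose that $f^*$ satisfies \eqref{e.exp} in the norm $\|\cdot\|_\Lambda$, with $r<e^h$.
\begin{enumerate}
\item There is a unique integer $k=k(\Lambda)\ge0$ such that
$$
m=\lim_n\frac1n\sum_{i=1}^ni^{-k}e^{-ih}f^{i*}\varphi_0
$$
exists in $\cB(\Lambda)$ and is non-zero. It is non-negative, and $f^*m=e^hm$.
\item Given $\eps>0$, there is $\theta<1$ such that for every smooth function $\psi$ and every $n$ there is a form $\varphi$ with
$$
\|\varphi\|_{C^s}\le Ce^{\eps n}\|\psi\|_{C^s},\qquad
\|(\psi\circ f^n)\,m-e^{-nh}f^{n*}\varphi\|_\Lambda\le C\theta^n\|\psi\|_{C^s}.
$$
In particular, the distance from $(\psi\circ f^n)\,m$ to $\cE$ tends to zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Collect like terms in the expansion of $f^{n*}\varphi_0$ on $\Lambda$. By the definition of $h$, the largest modulus of a resonance that appears is $e^h$. Let $k$ be the largest power of $n$ that appears with this modulus. For $|\zeta|=e^h$, the coefficient of $n^k\zeta^n$ is the Ces\`aro limit $m_\zeta$ of $n^{-k}\zeta^{-n}f^{n*}\varphi_0$. So $|m_\zeta(g)|\le m(g)$ for $g\ge0$, where $m=m_{e^h}$. Some $m_\zeta$ is non-zero, hence so is $m$. The remaining claims of (1) follow from the formula for $m$.

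For (2), take a polynomial $Q$ that vanishes to order exactly $k$ at $e^h$ and to high order at the other resonances. After normalizing $Q$, the forms $\varphi_l=e^{-lh}f^{l*}Q(f^*)\varphi_0$ satisfy $\|\varphi_l-m\|_\Lambda\le C(re^{-h})^l$. Also $\|\varphi_l\|_{C^s}\le C^l$ for $l\ge1$. Put $\varphi=\psi\varphi_l$, with $l=\lceil cn\rceil$ and $c$ small. Since $(\psi\circ f^n)m=e^{-nh}f^{n*}(\psi m)$, the estimate follows from \eqref{e.chop}. The last claim follows from \eqref{e.exp} if $e^\eps r<e^h$.
\end{proof}

\subsection{Finiteness of measures of maximal $u$-entropy}\label{s.mme}

Use the expansion for $\Lambda=M$, with $r<e^h$ and $h=h(M)$. Let $\nu$ be an ergodic measure of maximal $u$-entropy, and let $\Lambda_\nu$ be the smallest compact saturated set containing its support. This set is invariant and $h(\Lambda_\nu)=h$, so Lemma~\ref{l.m} applies to it.

The set \eqref{e.closed} for $\Phi=m$ is invariant. It cannot have full $\nu$-measure, since it would then be all of $\Lambda_\nu$. So it has measure zero. By recurrence, for almost every $x$ there is $R$ such that $m(W_R(f^n(x)))>0$ for infinitely many $n$. Pulling back, we see that $x$ lies in the support of $m|W(x)$. By Lemma~\ref{l.entropy}, the conditional measures of $\nu$ are given by $m$.

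The integer $k(\Lambda_\nu)$ is at most $\max_ik_i$. So it suffices to bound the number of distinct $\nu_1,\dots,\nu_N$ for which it takes a given value. Let $\Lambda$ be the union of their sets $\Lambda_{\nu_a}$. It has the same value of $k$, and its family $m$ restricts to that of each $\Lambda_{\nu_a}$.

Choose smooth functions $\psi_a$ with $\int\psi_a\,d\nu_b=\delta_{ab}$. Choose test functions $g_b\ge0$ with $m(g_b)=1$, each supported in an atom of $\xi$ on which $m$-almost every point is generic for $\nu_b$. The elements
$$
e_{a,n}=\frac1n\sum_{i<n}(\psi_a\circ f^i)\,m
$$
satisfy $e_{a,n}(g_b)\to\delta_{ab}$, by dominated convergence. Their distance to $\cE$ tends to zero, by Lemma~\ref{l.m}(2). Hence $N\le\dim\cE$. This completes the proof of Theorem~\ref{A}.

\section{Proof of Theorem~\ref{B}}\label{s.B}

\begin{lemma}\label{l.compare}
Let $\Lambda$ be compact, invariant and saturated. Let $\cN\subset\cB(\Lambda)$ be a non-empty compact set of non-negative elements with $e^{-h}f^*\cN=\cN$. Suppose that no element of $\cN$ vanishes on an entire leaf. Then all elements of $\cN$ have full support in every leaf, and there is $C$ such that $\nu\le C\nu'$ for all $\nu,\nu'\in\cN$. Moreover, $\vol f^n(W_1(x))$ is comparable to $e^{nh}$, uniformly in $x\in\Lambda$.
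\end{lemma}

\begin{proof}
By compactness there are $R$ and $c$ such that $c\le\nu(W_R(x))\le1/c$ for all $\nu\in\cN$ and $x\in\Lambda$. By Fubini's theorem, every Borel subset $A$ of a leaf then satisfies
$$
\vol(A)\le C\nu(A^{+R}),\qquad\nu(A)\le C\vol(A^{+R}).
$$
For each $n$ we may write $\nu(A)=e^{-nh}\nu_n(f^n(A))$, with $\nu_n\in\cN$. This gives full support and the comparison of volumes with $e^{nh}$.

Now let $A$ be compact and let $U\supset A$ be open in the same leaf. For large $n$ we have $(f^n(A))^{+2R}\subset f^n(U)$. Therefore
$$
\nu(A)\le Ce^{-nh}\vol\big((f^n(A))^{+R}\big)\le C^2e^{-nh}\nu'_n(f^n(U))=C^2\nu'(U).
$$
By regularity, $\nu\le C^2\nu'$.
\end{proof}

Let $\Lambda$ be a minimal set of period $q$. Theorem~\ref{t.local}(1), applied to the orbit of $\Lambda$, gives an expansion for $F^*$ on $\Lambda$ with rate less than $e^h$. This is all we shall use, so we write $f$ instead of $F$. Let $m$ be given by Lemma~\ref{l.m}. By \eqref{e.closed} and minimality, a non-zero element of $\cB(\Lambda)$ does not vanish on any leaf. So Lemma~\ref{l.compare} applies to $\{m\}$. Hence $m$ has full support, $k(\Lambda)=0$, and $\|f^{n*}\varphi\|_\Lambda\le Ce^{nh}\|\varphi\|_{C^0}$.

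\begin{lemma}
There is a bounded functional $T$ on $C^s$ forms such that
\begin{equation}\label{e.gap}
\|e^{-nh}f^{n*}\varphi-T(\varphi)\,m\|_\Lambda\le C\theta^n\|\varphi\|_{C^s}.
\end{equation}
\end{lemma}

\begin{proof}
Take $\varphi$ real. The sequence $e^{-nh}f^{n*}\varphi$ is bounded. So, up to an exponentially small error, it is a finite sum $\sum\zeta^nm_\zeta$ over distinct $\zeta$ of modulus $1$. Each $m_\zeta$ is a Ces\`aro limit. Thus $f^*m_\zeta=\zeta e^hm_\zeta$, and $|m_\zeta(g)|\le Cm(g)$ for $g\ge0$.

Suppose $m_\zeta\neq0$. Let $a>0$ be the least number such that
$$
\nu_\eta=am-\operatorname{Re}(\eta\,m_\zeta)\ge0\quad\text{for all }|\eta|=1 .
$$
We have $e^{-h}f^*\nu_\eta=\nu_{\zeta\eta}$. If no $\nu_\eta$ were zero, Lemma~\ref{l.compare} applied to $\{m\}\cup\{\nu_\eta\}$ would give $\nu_\eta\ge cm$ for all $\eta$, against the choice of $a$. So $\nu_\eta=0$ for some $\eta$, and then $\operatorname{Re}(\zeta^n\eta\,m_\zeta)=am$ for all $n\ge0$. Averaging over $n$ shows that $\zeta=1$. As $m_1$ is real, it is a multiple of $m$.
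\end{proof}

\emph{Unique ergodicity.} Let $\tau$ be an invariant transverse measure on $\Lambda$, and put $\tau_n=f^{-n}_*\tau$. Then $\langle\tau_n,m\rangle=e^{-nh}\langle\tau,m\rangle$. By \eqref{e.mt}, $\bar\tau_n(M)\le C\langle\tau_n,m\rangle$. So \eqref{e.gap} gives
$$
\langle\tau,\varphi\rangle=\langle\tau_n,f^{n*}\varphi\rangle=T(\varphi)\langle\tau,m\rangle+O(\theta^n).
$$
Thus $\tau$ is determined by the total mass $\langle\tau,m\rangle$ of $m\times\tau$, which proves (1). Normalize this mass to $1$. Then $T=\langle\tau,\cdot\rangle$ and $f_*\tau=e^h\tau$, so $\mu=m\times\tau$ is an invariant probability.

\emph{Hitting measures.} Taking $\varphi=\psi\varphi_0$ in \eqref{e.gap}, we get
\begin{equation}\label{e.equi}
e^{-nh}\int(g\circ f^{-n})\,\psi\,d\vol=m(g)\int\psi\,d\bar\tau+O(\theta^n\|g\|\,\|\psi\|),
\end{equation}
with $C^s$ norms, for $g$ supported in a ball of fixed radius. The left side is bounded by $C\|g\|_{C^0}\|\psi\|_{C^0}$. So we may mollify $g$ and $\psi$ at scale $e^{-\eps n}$, with $\eps$ small. This shows that \eqref{e.equi} holds with H\"older norms, for another $\theta<1$.

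By a partition of unity, we may assume that $\hat\psi$ is supported in a cross-section of one foliation box. Extend it as a constant along plaques, and multiply by a bump function that has integral $1$ on each plaque. The result $\psi$ is H\"older, because the holonomies are, and $\int\psi\,d\bar\tau=\int\hat\psi\,d\tau_S$. The function $g\circ f^{-n}$ varies by $O(\lambda^{-\alpha n})$ on each plaque, and its support meets $O(e^{nh})$ plaques. So \eqref{e.equi} implies (2).

For almost every $R$, the monotone function $R\mapsto m(W_R(x))$ is differentiable. The indicator of $W_R(x)$ then lies between two Lipschitz functions of norm $O(1/t)$ whose $m$-integrals differ by $O(t)$. Taking $t=\theta^{n/2}$, and treating the positive and negative parts of $\hat\psi$ separately, proves the last claim of the theorem.

\emph{Mixing and entropy.} By Lemma~\ref{l.m}(2) and \eqref{e.gap}, there are numbers $c_n$ such that $(\psi\circ f^n)m=c_nm+O(\theta^n\|\psi\|_{C^s})$. Pairing with $\tau$ identifies $c_n$, and gives
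\begin{equation}\label{e.mix}
\Big\|(\psi\circ f^n)\,m-\Big(\int\psi\,d\mu\Big)m\Big\|_\Lambda\le C\theta^n\|\psi\|_{C^s}.
\end{equation}
Multiplying by a second smooth function and pairing with $\tau$ gives exponential decay of correlations for smooth observables. Mollification extends it to H\"older ones.

By Lemma~\ref{l.entropy}, every invariant probability $\nu$ on $\Lambda$ has $u$-entropy at most $h$, and $\mu$ attains this value. If $\nu$ attains it too, then
$$
\int\psi\,d\nu=\int\frac1{m(\xi(x))}\int_{\xi(x)}\psi\circ f^n\,dm\ d\nu(x).
$$
Approximate the indicator of $\xi(x)$ in $L^1(m)$ by test functions. Then \eqref{e.mix} shows that the right side tends to $\int\psi\,d\mu$. So $\nu=\mu$, and Theorem~\ref{B} is proved.

\section{Proof of Theorems~\ref{C} and~\ref{D}}\label{s.CD}

\subsection{The conservative case}

Let $\Lambda$ be a minimal set, of period $q$. For smooth $\psi$, the sequence $(\psi\circ f^n)\varphi_0$ is bounded in $\cB(M)$. By Theorem~\ref{t.local}(2), its averages along the multiples of $q$ converge to an element $e_\psi$ of a fixed finite-dimensional space. Let $g_x\ge0$ be a test function on $W(x)$, of integral $1$, that depends continuously on $x\in M$.

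Let $\psi^+$ be the Birkhoff average of $\psi$ for $f^q$. It coincides almost everywhere with the backward average, which is constant on leaves. By the absolute continuity of $\cF$, it follows that $\psi^+(x)=e_\psi(g_x)$ for almost every $x$. So every $\psi^+$ has a continuous version, in a fixed finite-dimensional space. The $\psi^+$ are dense among the $f^q$-invariant $L^2$ functions. Hence the indicator of every $f^q$-invariant set has a continuous version, and is constant since $M$ is connected.

Thus $f^q$ is ergodic, and by continuity $e_\psi(g_x)$ is the mean of $\psi$ for every $x$. Take $x\in\Lambda$, and take $\psi\ge0$ vanishing on $\Lambda$. Then $\psi$ has mean zero. So $\Lambda=M$.

For the generic statement, let $\mathcal T(f)$ be the set of probabilities of the form $\bar\tau$, defined with Riemannian volume on the leaves. A probability $\nu$ belongs to $\mathcal T(f)$ if and only if $d\nu(x)\,d\vol(y)$ is symmetric on pairs of nearby points in the same plaque. Plaques depend continuously on $f$ in the $C^1$ topology, so $\mathcal T$ is upper semi-continuous. Therefore $\{f:\operatorname{diam}\mathcal T(f)<1/k\}$ is $C^1$-open for each $k$. It is dense in class $C^\infty$ by what we just proved, and so it is dense in class $C^1$ by Avila's regularization theorem~\cite{Avi}. This proves Theorem~\ref{C}.

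\subsection{Homogeneous growth}

Let $m$ be given by Lemma~\ref{l.m} for $\Lambda=M$. By \eqref{e.hg} and the formula for $m$, it does not vanish on any leaf. By Lemma~\ref{l.compare}, all leaves grow like $e^{nh(M)}$. So the measures listed in Theorem~\ref{D} have maximal $u$-entropy, and they are ergodic by Theorem~\ref{B}.

Conversely, let $\nu$ be an ergodic measure of maximal $u$-entropy. By Lemma~\ref{l.entropy} its conditional measures are given by $m$. The sets $f^n(\xi(f^{-n}(x)))$ exhaust $W(x)$ for $\nu$-almost every $x$. So $m$-almost every point of $\nu$-almost every leaf is generic for $\nu$.

Let $\Lambda\subset\Lambda_\nu$ be a minimal set, with $\Lambda_\nu$ as in Section~\ref{s.mme}. Let $\psi\ge0$ be a smooth function whose zero set is the orbit of $\Lambda$. The averages of $(\psi\circ f^n)m$ are bounded and asymptotic to $\cE$, so they have a limit point $e\in\cB(M)$. It equals $(\int\psi\,d\nu)m$ on $\nu$-almost every leaf, and hence on $\Lambda_\nu$ by \eqref{e.closed}. It also vanishes on $\Lambda$. So $\int\psi\,d\nu=0$, that is, $\nu$ lives on the orbit of $\Lambda$. Theorem~\ref{B}(3) now identifies $\nu$, which proves Theorem~\ref{D}.

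It remains to check \eqref{e.hg} in Example~\ref{ex}, which we do by Margulis' holonomy argument. By \cite{HPS}, $f$ has an invariant center-stable foliation, homeomorphic to the weak stable foliation of the flow. So its leaves are dense. Moreover, $f$ moves each point by about one unit along its center leaf. It follows that the forward images of a center-stable path of bounded length are homotopic, in the leaf, to paths of bounded length.

By density and compactness, there is $t>0$ such that each $W_{2t}(x)$ is mapped injectively into each $W_1(y)$ by a center-stable holonomy along paths of bounded length. The conjugates of this holonomy by $f^n$ are again holonomies along paths of bounded length. So there is $t'>0$ such that they send $t$-separated subsets of $f^n(W_t(x))$ to $t'$-separated subsets of $f^n(W_1(y))$, for all $n$. This gives \eqref{e.hg}.

\section{Orbits with many close returns}\label{s.count}

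We treat forms and functions together. They correspond to $\kappa=1$ and $\kappa=0$, respectively. Fix $f_0$. A \emph{setting} consists of the following data.
\begin{itemize}
\item An open set $\Omega_0\subset\Omega$, defined by conditions on finitely many layers.
\item A metric, a cone field and constants as in Section~\ref{s.cones}, which serve for all the maps $f_\omega$ with $\omega\in\Omega_0$.
\item If $\kappa=1$: a smooth function $\chi:M\to[0,1]$ and a number $p>0$, such that the conclusion of Lemma~\ref{l.growth} holds for $K=\supp\chi$ and for all sequences of these maps. We put $p_0=0$.
\item If $\kappa=0$: the function $\chi=1$, the number $p=0$, and a number $p_0\in[-u\log\lambda,0)$.
\end{itemize}
Fix a setting, and integers $s\ge2$ and $R$. Let $B_t$ be the closed ball of radius $t$ in $\mathbb R^u$. A \emph{standard disk} is a $u$-disk $\gamma:B_2\to M$ with $\|\gamma\|_{C^s}\le R$ and $\|D\gamma\,v\|\ge|v|/R$ for all $v$.

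Put $t_j=j(j+1)/2$. Given a large $n$, define
$$
t_J\le n<t_{J+1},\qquad J'=\lceil J^{9/10}\rceil,\qquad n'=n-t_{J'} .
$$
Then $J$ is of order $\sqrt n$, $n'=n-o(n)$, and $\varrho_{J'}\le\exp(-J^{9/8})$.

Fix $N\ge1$ and a standard disk $\gamma$. For $q=1,\dots,2N$, let $(F^q_t)_{t\ge1}$ be a sequence of maps $f_\omega$ with $\omega\in\Omega_0$. Assume that all the parameters involved have the same layers of index at most $J'$. A point $y=(y^1,\dots,y^{2N})$ of $B_1^{2N}$ determines $2N$ orbits
$$
x^q_t=F^q_t\circ\dots\circ F^q_1(\gamma(y^q)).
$$
We call the pairs $(q,t)$ \emph{sites}, order them lexicographically, and call $x^q_t$ the position of the site. The sites $(q,n-t_j)$ with $J'<j\le J$ are \emph{marked}. The marked site $(q,n-t_j)$ is \emph{isolated} if every other site $(q',t')$ with $t'<n'$ has its position more than $2\varrho_j$ away, in the reference metric.

Let $\cY$ be the set of $y$ such that no marked site is isolated and $x^q_t\in\supp\chi$ for all $q$ and all $t<n'$. Let $\Jac^q$ be the Jacobian of $y^q\mapsto x^q_{n'}$.

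\begin{proposition}\label{p.count}
Uniformly in $\gamma$ and in the sequences of maps,
$$
\int_{\cY}\prod_{q=1}^{2N}(\Jac^q)^\kappa\,dy\le e^{N(p+p_0)n+o(n)} .
$$
\end{proposition}

\begin{proof}
\emph{Step 1: half of the sites are repeats.} Let $y\in\cY$. Any two of our maps are within $C\varrho_{J'}$ of each other in the $C^0$ distance. So, for any two sites and any $i\ge0$,
\begin{equation}\label{e.shadow}
d(x^q_{t+i},x^{q'}_{t'+i})\le CL^i\big(d(x^q_t,x^{q'}_{t'})+\varrho_{J'}\big).
\end{equation}
Put $\eps_n=L^{2J}\varrho_{J'}$. Note that $JL^{2J}\eps_n\to0$.

Each site $(q,t)$ with $J\le t<n'$ comes fewer than $J$ steps after a marked site. That site is not isolated. So by \eqref{e.shadow}, $(q,t)$ has a \emph{partner}: a different site, with time less than $n'+J$, whose position is within $\eps_n$ of $x^q_t$.

Among the sites with time less than $n'+J$, call a site a \emph{repeat} if the position of some earlier site is within $2\eps_n$ of its own. If $(q,t)$ is not a repeat, then its partner comes later and is a repeat. Two sites with the same partner are within $2\eps_n$ of each other, so one of them is a repeat. Thus the partner map is injective on non-repeats, and takes them to repeats. It follows that there are at least $N(n'-J)$ repeats.

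\emph{Step 2: half of the blocks are copies.} Let $l_*J$ be the least multiple of $J$ that is at least $n'+4J$. For $0\le l<l_*$, the \emph{block} $(q,l)$ is the part of the $q$th orbit between the times $lJ$ and $(l+1)J$. It is a \emph{copy} if there is a site $(q',t')$, its \emph{source}, which is earlier than $(q,lJ)$ and satisfies $t'+J\le l_*J$ and
$$
d(x^q_{lJ+i},x^{q'}_{t'+i})\le\delta/J\quad\text{for }0\le i\le J .
$$
If $(q,t)$ is a repeat and $t\le lJ<t+J$, then $(q,l)$ is a copy, by \eqref{e.shadow}. So there are at least $N(n'-J)/J$ copies.

Since $l_*=O(J)$, there are only $e^{O(J\log J)}=e^{o(n)}$ ways to specify a set of copies together with their sources. Fix one such choice with at least $N(n'-J)/J$ copies. Let $\cY'\subset\cY$ be the set of $y$ for which it is valid. It suffices to bound the integral over $\cY'$.

\emph{Step 3: a tree of pieces.} For each $q$ we construct a tree of subsets of $B_1$, called pieces. The image at time $lJ$ of a piece of level $l$ will have intrinsic diameter at most $\delta$. The pieces of level $1$ form a partition of $B_1$ with at most $e^{CJ}$ elements. From time $J$ on, the image of $B_1$ is at distance at least $\delta_0$ from the boundary of the image of $B_2$.

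Given a piece of level $l<l_*$, discard its points that are outside $\supp\chi$ at some time in $[lJ,(l+1)J)\cap[0,n')$. In the image of the remainder at time $(l+1)J$, choose a maximal $\delta/2$-separated set for the intrinsic metric. Its Voronoi cells define the children of the piece. The \emph{weight} of a child is the supremum on it of $\mathcal J^{\kappa-1}$, where $\mathcal J$ is the Jacobian along the disk from time $lJ$ to time $(l+1)J$.

Each weight is at most $e^{p_0J}$. If $(l+1)J\le n'$, then the weights of the children of a piece add up to at most $Ce^{pJ}$. For $\kappa=1$ this is Lemma~\ref{l.growth}. For $\kappa=0$, note that the balls of radius $\delta/4$ around the separated points are disjoint, and that their preimages at time $lJ$ lie in a ball of radius $2\delta$. The images of a standard disk have uniformly bounded curvature, so Jacobians have bounded distortion along the backward orbits of these balls. Hence each preimage has volume at least $c$ times the corresponding weight, and the bound follows.

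For the last few levels, with $(l+1)J>n'$, we use the trivial bound $e^{CJ}$ for the sum of the weights. Finally, by a change of variables, the integral of $(\Jac^q)^\kappa$ over a piece of level $l_*$ is at most $e^{CJ}$ times the product of the weights along its branch.

\emph{Step 4: summation.} We sum these products over the $2N$-tuples of branches that meet $\cY'$, choosing the pieces in the lexicographic order of the blocks. We claim that at a copy $(q,l)$, with $l\ge1$, only a bounded number of children can be chosen.

Let $y,\tilde y\in\cY'$ lie in all the pieces chosen so far. By backward contraction along disks, their positions differ by at most $\delta$ at all sites up to $(q,lJ)$ with time at most $l_*J$. Fix $0\le i\le J$. Passing to the source, and repeating this at most $J$ times if the source overlaps the block, we find such a site whose position is within $\delta$ of $x^q_{lJ+i}$. This site is the same for $y$ and for $\tilde y$. Hence $d(x^q_{lJ+i},\tilde x^q_{lJ+i})\le3\delta$ for $0\le i\le J$.

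The intrinsic distance between these two points is at most $\delta$ for $i=0$. If it is at most $6\delta$ for some $i<J$, then it is at most $6L\delta<\delta_0/2$ for $i+1$, and so it is again at most twice the distance in $M$. Thus it is at most $6\delta$ at time $(l+1)J$. This proves the claim.

So a copy contributes a factor $Ce^{p_0J}$ to the sum, and any other block contributes a factor $Ce^{pJ}$. There are boundedly many exceptions, each contributing $e^{CJ}$. There are $(2N+o(1))n/J$ blocks, at least $(N-o(1))n/J$ of them are copies, and $p_0<p$. The proposition follows.
\end{proof}

\section{Proof of the resonance expansion}\label{s.E}

Fix a setting. Let $\cL=\cL_\omega$ be the operator $\varphi\mapsto\chi f_\omega^*\varphi$, acting on forms if $\kappa=1$ and on functions if $\kappa=0$.

A \emph{standard pair} $\ell=(\gamma,g)$ is a standard disk together with a real function $g$ supported in $B_1$, with $\|g\|_{C^s}\le1$. Put $\ell(\varphi)=\int g\,\gamma^*\varphi$, where for $\kappa=0$ the integral is with respect to $dy$. Let $\|\varphi\|_w$ be the supremum of $|\ell(\varphi)|$ over all standard pairs. This norm does not depend on $\omega$. For $R$ large, it dominates a multiple of the norm $\|\cdot\|_M$ of $f_\omega$.

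Let $A_j$ be the average of $\cL_\omega$ over the layer $\omega_j$, the other layers being fixed. We use it only for $j>j_1$, where $j_1$ is so large that (L) and Lemma~\ref{l.smooth} hold, and that these layers do not enter the definition of $\Omega_0$. Define
$$
D_i=\begin{cases}\cL-A_j&\text{if }i=t_j\text{ with }j>j_1,\\ \cL&\text{otherwise,}\end{cases}
\qquad V_n=D_n\cdots D_1,\qquad V_0=\mathrm{Id}.
$$
By induction on $n$,
\begin{equation}\label{e.renewal}
\cL^n=V_n+\sum_{j>j_1,\ t_j\le n}\cL^{n-t_j}A_jV_{t_j-1}.
\end{equation}

\subsection{Averaging is smoothing}

\begin{lemma}\label{l.smooth}
For $R$ and $j$ large, $\|A_j\varphi\|_{C^{s+1}}\le\exp(Cj^{3/2})\|\varphi\|_w$.
\end{lemma}

\begin{proof}
Write $f_\omega=G_1\circ H_j\circ G_2$. The maps $G_1$ and $G_2$ do not depend on $\omega_j$, and they and their inverses are bounded in every $C^k$ norm. Given $x_0$, choose $d$ of the fields $Y_{j,i}$ that are coordinate fields on $B(x_0,c\varrho_j)$. Call their parameters $v\in[-1,1]^d$, and freeze all the others.

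For $x\in B(x_0,c\varrho_j/2)$, the map $v\mapsto H_j(G_2(x))$ has derivative $a_j(\mathrm{Id}+O(a_j/\varrho_j))$ in the chart. So it embeds the cube. The derivatives of its inverse, including those with respect to $x$, are bounded by powers of $1/a_j$. The density of $v$ is smooth and supported in the cube. Hence the change of variables $x'=f_\omega(x)$ writes the average of $\cL_\omega\varphi(x)$ over $v$ as $\int\Gamma(x,x')\varphi(x')\,dx'$. The kernel $\Gamma$ is smooth, matrix-valued, and satisfies $\|\Gamma\|_{C^{2s+1}}\le a_j^{-C}$.

It remains to see that $|\int\Gamma_0\varphi\,dx'|\le C\|\Gamma_0\|_{C^s}\|\varphi\|_w$ for any smooth section $\Gamma_0$ of the dual bundle. By a partition of unity we may work in a small chart. If $\kappa=1$, choose finitely many constant $u$-planes in the cone whose $u$-vectors form a basis of $\bigwedge^u\mathbb R^d$, and expand $\Gamma_0$ in that basis. If $\kappa=0$, one plane is enough. Fubini's theorem along the parallel planes writes each term as an integral of standard pairs, with total mass at most $C\|\Gamma_0\|_{C^s}$.
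\end{proof}

\subsection{Moments of the remainder}

Let $J$, $J'$ and $n'$ be as in Section~\ref{s.count}, and put $\tilde V_n=D_n\cdots D_{t_{J'}+1}$.

\begin{lemma}\label{l.moment}
Fix $N\ge1$. Let $\ell=(\gamma,g)$, where $\gamma$ is a standard disk and $g$ is real, supported in $B_1$ and bounded by $1$. Let $\varphi$ be real and continuous, with $\|\varphi\|_{C^0}\le1$. Then, uniformly in $\ell$ and $\varphi$,
$$
\mathbb E\big[1_{\Omega_0}\,\ell(\tilde V_n\varphi)^{2N}\big]\le e^{N(p+p_0)n+o(n)} .
$$
\end{lemma}

\begin{proof}
In $\ell(\tilde V_n\varphi)$, the operator $D_i$ corresponds to the step of the orbit that starts at time $n-i$. So the factors $\cL-A_j$ correspond to the marked times $n-t_j$. For each marked site $(q,n-t_j)$, introduce an independent copy $\omega_j^q$ of the layer $\omega_j$, and a label $\sigma^q_j\in\{0,1\}$.

Define sequences $F^q_t$ as follows. At a marked site with label $1$, the step is made by the map whose parameter is $\omega$ with $\omega_j$ replaced by $\omega^q_j$. Every other step is made by $f_\omega$. Expanding the power, we get
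$$
\mathbb E\big[1_{\Omega_0}\,\ell(\tilde V_n\varphi)^{2N}\big]
=\int_{B_1^{2N}}\sum_\sigma(-1)^{|\sigma|}\,\mathbb E\Big[1_{\Omega_0}\prod_{q=1}^{2N}I^q\Big]\,dy .
$$
Here $I^q$ is the product of $g(y^q)$, of $\prod_{t<n'}\chi(x^q_t)$, and of the value at $y^q$ of the pull-back of $\varphi$ under $y^q\mapsto x^q_{n'}$. So $|I^q|\le C(\Jac^q)^\kappa$. Also, $I^q$ depends only on the germs of the steps along the orbit.

Fix $y$. We claim that the samples $(\sigma,\omega,(\omega_j^q))$ with an isolated marked site contribute zero. Take a marked site $(q,n-t_j)$ and a set $I$ of indices in layer $j$. Let $\Xi$ be the set of samples for which this site is the first isolated one, and for which
$$
I=\{i:d(c_{j,i},x^q_{n-t_j})\le\varrho_j\}.
$$
Consider the involution that changes the label $\sigma^q_j$ and exchanges $\omega_{j,i}$ with $\omega^q_{j,i}$ for all $i\in I$. It preserves the product of the counting measure and the probability, and it preserves the condition $\omega\in\Omega_0$.

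Apply it to a sample in $\Xi$. By (L), the germ of the step at the site $(q,n-t_j)$ does not change, since it uses the same numerical values of the parameters as before. Every other site with time less than $n'$ is more than $2\varrho_j$ away. By (L) again, the germ of its step does not involve the exchanged variables. By induction on time, all the positions and germs are unchanged. So the involution maps $\Xi$ to itself, preserves $\prod_qI^q$, and reverses the sign $(-1)^{|\sigma|}$. The contribution of $\Xi$ is therefore zero. The sets $\Xi$ partition the samples with an isolated marked site, which proves the claim.

Now exchange the order of integration. For each sample, what remains is an integral over the set $\cY$ of Section~\ref{s.count}. Proposition~\ref{p.count} bounds it, and there are only $2^{O(J)}=e^{o(n)}$ labelings $\sigma$.
\end{proof}

\begin{lemma}\label{l.V}
Let $r>r_0=e^{(p+p_0)/2}$. For all large $s$, all $R$, and almost every $\omega\in\Omega_0$, there is $C$ such that $\|V_n\varphi\|_w\le Cr^n\|\varphi\|_{C^s}$ for all $n$ and $\varphi$.
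\end{lemma}

\begin{proof}
We have $V_n=\tilde V_nV_{t_{J'}}$. The norm of $V_{t_{J'}}$ on $C^s$ is at most $C^{t_{J'}}=e^{o(n)}$. So it suffices to bound $\tilde V_n$, on real $\varphi$ with $\|\varphi\|_{C^s}\le1$. Choose $\eps>0$ with $r_0e^{(2d+2)\eps}<r$.

Take smooth partitions of unity $(\vartheta_a)$ on $B_1$ and $(\vartheta'_b)$ on $M$, subordinate to balls of radius $e^{-\eps n}$. They split $\ell(\tilde V_n\varphi)$ into $O(e^{2d\eps n})$ terms $\ell_a(\tilde V_n(\vartheta'_b\varphi))$, where $\ell_a=(\gamma,\vartheta_ag)$.

On such a ball, a map with bounded $C^s$ norm is determined, up to $O(e^{-(s-1)\eps n})$ in the $C^1$ norm, by its Taylor coefficients of order less than $s$ at the center, rounded to precision $e^{-s\eps n}$. So for each $(a,b)$ there is a list of at most $e^{C_sn}$ triples $(\gamma,g,\varphi)$ of the kind considered, such that every triple is that close to one in the list on the relevant balls. The lists do not depend on $\omega$.

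The norms of $\tilde V_n$ on $C^0$ and $C^1$ are at most $C_0^n$, with $C_0$ independent of $s$. So replacing a triple by its approximation changes the corresponding term by $O(C_0^ne^{-(s-2)\eps n})$. This is $O(r_0^n)$ if $s$ is large.

By Lemma~\ref{l.moment} and Markov's inequality, a listed term exceeds $r_0^ne^{\eps n}$ in modulus with probability at most $e^{-2N\eps n+o(n)}$. Choose $N$ with $2N\eps>C_s+2d\eps+1$. By the Borel--Cantelli lemma, almost surely no listed term does so, for all large $n$. Adding up the terms proves the lemma.
\end{proof}

\subsection{The renewal equation}

Take $r$, $s$, $R$ and $\omega$ as in Lemma~\ref{l.V}, with $R$ large. Since $j^{3/2}=o(t_j)$, Lemmas~\ref{l.smooth} and~\ref{l.V} show that the series
$$
\mathcal K(z)=\sum_{j>j_1}z^{t_j}A_jV_{t_j-1},\qquad\mathcal V(z)=\sum_{n\ge0}z^nV_n
$$
converge for $|z|<1/r$. The first converges as an operator from $C^s$ to $C^{s+1}$, and the second as an operator from $C^s$ to $\cB(M)$. So $\mathcal K(z)$ is a holomorphic family of compact operators on $C^s$, with $\mathcal K(0)=0$. By \eqref{e.renewal}, for small $z$,
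$$
\sum_{n\ge0}z^n\cL^n=\mathcal V(z)\,(\mathrm{Id}-\mathcal K(z))^{-1}.
$$
By the analytic Fredholm theorem \cite[Appendix~C]{DZ}, the right side is meromorphic in $|z|<1/r$, and the coefficients of its polar parts have finite rank. Take $r'>r$ such that there is no pole on $|z|=1/r'$. Cauchy's formula on that circle gives \eqref{e.exp} with rate $r'$. The resonances are the inverses of the poles inside the circle. Hence, almost surely on $\Omega_0$, the operator $\cL$ has an expansion with every rate larger than $e^{(p+p_0)/2}$.

It remains to reduce to countably many settings. Fix a countable family of smooth cut-off functions such that, for every compact set and every neighborhood of it, some member equals $1$ near the set and is supported in the neighborhood. Consider only settings in which $\chi$ belongs to this family and $p$, $p_0$ are rational. For each value of $(u,\kappa,\chi,p,p_0)$, the union of the corresponding open sets $\Omega_0$ is a union of countably many of them, because $\Omega$ is second countable. Discard the null sets of these countably many settings.

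Let $\omega$ be any remaining parameter such that $f_\omega$ is partially hyperbolic. Let $\Lambda$ and $r$ be as in Theorem~\ref{t.local}(1), and choose a rational $p$ with $h(\Lambda)<p<2\log r$. Take $K$ and $\mathcal U$ from Lemma~\ref{l.growth}, and take $\chi$ in the family, equal to $1$ near $\Lambda$ and supported in $K$. The set $\mathcal U$ contains $f_{\omega'}$ whenever sufficiently many of the first layers of $\omega'$ are close to those of $\omega$. So $\omega$ belongs to a setting with $\kappa=1$ and these data, and hence to one of the countably many settings with these data. As $r>e^{p/2}$, this proves part (1). In the same way $\omega$ belongs to a setting with $\kappa=0$, and $e^{p_0/2}<1$ gives part (2). The proof of Theorem~\ref{t.local} is complete.

\end{document}
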